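\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{question}{Question}
\newenvironment{recall}[1]{\par\medskip\noindent\textbf{Theorem \ref{#1}.}\itshape}{\par\medskip}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}

\begin{document}
\title{Boundedness Theorems for Invariant Symbols Adapted to Large Subspaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Muscalu, Tao, and Thiele proved that $n$-linear multipliers singular along a non-degenerate subspace $\Gamma\subset\R^n$ are bounded if $\dim\Gamma<\frac{n+1}{2}$, and Kesler found unbounded ones in every dimension from $\frac{n+3}{2}$ to $n-1$. We show that one half is not the threshold for the singular integrals
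\[
(f_1,\dots,f_n)\mapsto p.v.\int_{\R^d}\prod_{j=1}^n f_j(x+\alpha_j\cdot t)\,K(t)\,dt ,
\]
whose symbols are constant along $\Gamma$. If $\Gamma$ is rational and non-degenerate and has no quadratic modulation symmetry, these operators are bounded for all H\"older exponents $1<p_j\le\infty$, $1\le p<\infty$, and far below $p=1$, as long as $\dim\Gamma\le\big(1-C\frac{\log\log n}{\log n}\big)n$. The proof replaces the counting of trees of tiles by a single-scale estimate with a large power saving. That estimate concerns functions whose spectrum has little mass on sets of small additive dimension.
\end{abstract}

\section{Introduction}
In \cite{MTT}, C. Muscalu, T. Tao, and C. Thiele place the bilinear Hilbert transform \cite{LT} in a family of multipliers
\[
T_m(f_1,\dots,f_n)(x)=\int_{\R^n}m(\xi)\prod_{j=1}^n\hat f_j(\xi_j)e^{2\pi ix\xi_j}\,d\xi
\]
whose symbols are singular along a subspace. Their theorem uses two notions.

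\begin{definition}
For a subspace $\Gamma\subset\R^n$, the class $\mathcal M_\Gamma$ consists of the symbols with $|\partial^\beta m(\xi)|\le C_\beta\operatorname{dist}(\xi,\Gamma)^{-|\beta|}$ for every multi-index $\beta$.
\end{definition}

\begin{definition}
A subspace $\Gamma$ of dimension $\mathfrak d$ is non-degenerate if any $\mathfrak d$ of the $n+1$ coordinates parametrize $\tilde\Gamma=\{(\xi_0,\xi):\xi\in\Gamma,\ \xi_0+\dots+\xi_n=0\}$.
\end{definition}

\begin{theorem}[\cite{MTT}]\label{old}
If $\Gamma$ is non-degenerate, $\mathfrak d<\frac{n+1}2$, and $m\in\mathcal M_\Gamma$, then $T_m:L^{p_1}\times\dots\times L^{p_n}\to L^p$ whenever $1<p_j\le\infty$ and $0<\frac1p=\sum\frac1{p_j}\le1$.
\end{theorem}

Thiele \cite{Th} recorded as open whether the restriction on $\mathfrak d$ can be relaxed. Building on Muscalu's examples \cite{Mu}, R. Kesler showed that there is almost no room to do so for the whole class $\mathcal M_\Gamma$.

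\begin{theorem}[\cite{Ke}]\label{neg}
If $n\ge5$ and $\frac{n+3}2\le\mathfrak d<n$, uncountably many non-degenerate $\Gamma$ of dimension $\mathfrak d$ carry a symbol $m\in\mathcal M_\Gamma$ with $T_m$ unbounded.
\end{theorem}

The symbols in Theorem \ref{neg} vary along $\Gamma$, so they leave the question open for singular integrals. Put $d=n-\mathfrak d$ and write $\Gamma=\{\xi:\sum_j\xi_j\alpha_j=0\}$ with $\alpha_1,\dots,\alpha_n\in\R^d$. Call $m\in\mathcal M_\Gamma$ \emph{invariant} if it is constant on the cosets of $\Gamma$. Equivalently,
\[
T_m(f_1,\dots,f_n)(x)=\int_{\R^d}\prod_{j=1}^nf_j(x+\alpha_j\cdot t)\,K(t)\,dt
\]
for a distribution $K$ whose Fourier transform is a Mikhlin symbol. The case $d=1$ is the $n$-linear Hilbert transform.

Little is known about these operators beyond Theorem \ref{old}. Tao \cite{Tao} and Zorin-Kranich \cite{ZK} showed that the $n$-linear Hilbert transform truncated to $N$ scales has norm $o(N)$, and Durcik, Kova\v c, and Thiele \cite{DKT} obtained $N^{1-\epsilon}$. The fractional rank theorems of \cite{DPT,Zh} stay below one half. The trilinear Hilbert transform with slopes $1,2,3$, for which $\mathfrak d=\frac{n+1}2$, has recently been bounded \cite{OAI,Hu}. The literature does not appear to contain a bound, uniform in the truncation, for any non-degenerate subspace with $\mathfrak d>\frac{n+1}2$.

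Set $\alpha_0=0$ and $D=d+1$, and consider the linear forms $L_j(x,t)=x+\alpha_j\cdot t$ on $\R^D$, $0\le j\le n$. Non-degeneracy says that any $D$ of them are linearly independent.

\begin{definition}
$\Gamma$ is rational if the $\alpha_j$ can be taken in $\Z^d$. It is non-resonant if the quadratic forms $L_0^2,\dots,L_n^2$ are linearly independent.
\end{definition}

Non-resonance excludes symmetries under the quadratic modulations $f_j\mapsto e^{ic_jx^2}f_j$. Our main result allows $\mathfrak d/n$ to tend to $1$.

\begin{theorem}\label{main}
There is an absolute constant $C_0$ with the following property. Let $n\ge16$, and let $\Gamma\subset\R^n$ be rational, non-degenerate, and non-resonant, of dimension
\begin{equation}\label{range}
\mathfrak d=n-d\le\Big(1-C_0\frac{\log\log n}{\log n}\Big)n .
\end{equation}
Then for every invariant $m\in\mathcal M_\Gamma$ and all Schwartz functions,
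\[
\|T_m(f_1,\dots,f_n)\|_p\lesssim\prod_{j=1}^n\|f_j\|_{p_j}\qquad\text{if }\ 1<p_j\le\infty,\quad 0<\frac1p=\sum_{j=1}^n\frac1{p_j}\le\frac d6 .
\]
\end{theorem}

\begin{corollary}
Let $\epsilon>0$, let $n$ be large in terms of $\epsilon$, and let $\mathfrak d\le(1-\epsilon)n$. The conclusion of Theorem \ref{main} holds for a dense set of $\mathfrak d$-dimensional subspaces. One of them is given by $\alpha_j=(j,j^2,j^4,\dots,j^{2^{d-1}})$.
\end{corollary}

\begin{proof}
By Descartes' rule, a non-zero combination of $N$ monomials, one of which is $1$, has at most $N-1$ zeros in $[0,\infty)$. The exponents $0,1,2,4,\dots,2^{d-1}$ therefore give non-degeneracy. Their pairwise sums take at least $\binom d2+1\ge n+1$ values, which gives non-resonance. Both conditions are Zariski open in $(\alpha_j)$, so they hold on a dense set of rational tuples.
\end{proof}

Invariance cannot be dropped when $\mathfrak d>\frac{n+1}2$. Let every $f_j$ equal $N^{-1/2}\varphi(x)\sum_{|k|\le N}\epsilon_ke^{2\pi ikx}$, with Rudin--Shapiro signs $\epsilon_k$ and $\hat\varphi\ge0$ supported near $0$. Let $m$ be a sum of bumps of height $\epsilon_{\gamma_0}\cdots\epsilon_{\gamma_n}$ at the integer points $\gamma\in\tilde\Gamma\cap[-N,N]^{n+1}$. Then $\int f_0T_m(f_1,\dots,f_n)\gtrsim N^{\mathfrak d-(n+1)/2}$, while all norms and symbol constants stay bounded.

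To state the two estimates behind Theorem \ref{main}, write $\Pi_Vg=\sum_{\xi\in V}\hat g(\xi)e^{2\pi i\xi y}$ for $g\in L^2(\T)$ and $V\subset\Z$.

\begin{definition}
An $X$-cube is a set $\{\sum_i\epsilon_i\xi_i:\epsilon_i\in\{0,\pm1\}\}$ generated by at most $X$ real numbers $\xi_i$, repetitions allowed. It is an integer cube if the $\xi_i$ are integers. For $0<\tau\le1$, a function $g\in L^2(\T)$ is $\tau$-dispersed if $\|\Pi_Vg\|_2\le\tau$ for every integer $\tau^{-1}$-cube $V$.
\end{definition}

With $\alpha_j\in\Z^d$, put $b=\lfloor D/5\rfloor$ and $\Theta(g_0,\dots,g_n)=\int_{\T^D}\prod_{j=0}^ng_j(L_jv)\,dv$.

\begin{theorem}\label{single}
Let $\Gamma$ be as in Theorem \ref{main} and $1<r\le2$. Let $A,B\subset\{0,\dots,n\}$ be disjoint, with $|A|\le b+2$ and $|B|=b$. Suppose that $\|g_j\|_r\le1$ for $j\in A$, that $\|g_j\|_\infty\le1$ for $j\notin A$, and that $g_j$ is $\tau$-dispersed for $j\in B$. Then $|\Theta(g_0,\dots,g_n)|\lesssim\tau^{20}$.
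\end{theorem}

What matters here is the size of the exponent. It comes from a bound for the Gowers norms of functions with few frequencies.

\begin{theorem}\label{inverse}
There is an absolute constant $C_1$ with the following property. Let $s\ge1$, $\kappa=(C_1s)^s$, and $0<\delta\le\frac12$. Suppose that $\|g\|_{2^{s+2}}\le1$ and that $\|g-\Pi_Sg\|_2\le\delta^\kappa$ for some $S\subset\Z$ with $|S|\le e^{1/\delta}$. If $g$ is $\delta^\kappa$-dispersed, then $\|g\|_{U^{s+1}}\le\delta$.
\end{theorem}

\subsection{Open Questions}
Theorem \ref{main} does not reach the $n$-linear Hilbert transform. Since $C_0$ is large, it also goes beyond one half only for large $n$. Non-resonant subspaces exist down to codimension about $\sqrt{2n}$.

\begin{question}
Are invariant symbols bounded for every rational, non-degenerate, non-resonant subspace? A polynomial bound for $\kappa$ in terms of $s$ would extend our proof to $d\ge n^{1-c}$.
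\end{question}

\begin{question}
Does Theorem \ref{main} hold for irrational or resonant subspaces?
\end{question}

\subsection{Method of Proof and Organization}
On each dyadic interval we write $f_j$ as a bounded trigonometric polynomial plus a $\tau$-dispersed remainder. Terms with few remainders are paraproducts, except at $O(\tau^{-14})$ scales on average. This exponent does not depend on $n$, so the saving $\tau^{20}$ pays for it.

The use of regularity lemmas across scales goes back to \cite{Tao,ZK}. The relevance of the true complexity of Gowers and Wolf \cite{GW} was pointed out in \cite{DPT}. Our one deep input is Manners' polynomial bound for true complexity \cite{Ma}. Its exponent is far too small to be used directly, and it only serves to bound the number of relevant frequencies. The large exponent arises by applying the generalized von Neumann inequality \cite{Go,GT} to a tensor product of $b$ functions at once. We also use Chang's lemma \cite{Ch} and the device of replacing a function by its dual function, familiar from \cite{Ma,PP}. Local forms with vanishing marginals appear in \cite{OAI,Hu}, separated frequencies are treated in the spirit of Bourgain \cite{Bo}, and the passage through sparse forms follows \cite{CDO}.

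\S2 proves Theorem \ref{inverse}.

\S3 proves Theorem \ref{single}.

\S4 proves Theorem \ref{main}.

\subsection{Notation}
We write $e(y)=e^{2\pi iy}$ and $e_\xi(y)=e(\xi y)$, and identify $\T$ with $[0,1)$. Logarithms are natural. The constants $C,C_0,C_1,C_2$ are absolute. Those implied by $\lesssim$ and $O(\cdot)$ may depend on the $\alpha_j$, the exponents, and the symbol bounds, but never on $\tau$ or $\delta$. Cubes are symmetric and contain $0$. An $X$-cube has at most $3^X$ elements, and the sum of an $X$-cube and a $Y$-cube is an $(X+Y)$-cube. The $k$-fold sumset $kV$ of an $X$-cube has at most $(2k+1)^X$ elements.

\section{Gowers Norms of Functions with Few Frequencies}
Let $\Delta_kg(y)=g(y+k)\overline{g(y)}$, and $\Delta_h=\Delta_{h_1}\cdots\Delta_{h_l}$ for $h\in\T^l$. These operations commute, and $\|g\|_{U^{s+1}}^{2^{s+1}}=\int_{\T^s}|\int_\T\Delta_hg|^2\,dh$.

\begin{recall}{inverse}
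Let $\kappa=(C_1s)^s$ and $0<\delta\le\frac12$. If $\|g\|_{2^{s+2}}\le1$, if $\|g-\Pi_Sg\|_2\le\delta^\kappa$ with $|S|\le e^{1/\delta}$, and if $g$ is $\delta^\kappa$-dispersed, then $\|g\|_{U^{s+1}}\le\delta$.
\end{recall}

\subsection{Cubes and Dissociated Sets}
A set is \emph{dissociated} if no non-trivial combination of its elements with coefficients $0,\pm1$ vanishes.

\begin{lemma}\label{folner}
For every integer $X$-cube $V$ with $X\ge1$ there is an integer cube $E$ such that $|E+V|\le\frac32|E|$ and $E+E+V$ is a $CX^3$-cube.
\end{lemma}

\begin{proof}
Since $|kV|\le(2k+1)^X$, some $k\le CX^2$ has $|(k+1)V|\le\frac32|kV|$. Take $E=kV$.
\end{proof}

The next statement is a form of Chang's lemma \cite{Ch}.

\begin{lemma}\label{chang}
Let $a:\Z\to[0,\infty)$ be supported on at most $M$ points, with $\sum a^2\le1$. A dissociated set $\Xi$ of integers $\xi$ satisfying $\sum_\zeta a(\zeta)a(\zeta+\xi)\ge\epsilon$ has at most $2\epsilon^{-2}\log M$ elements.
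\end{lemma}

\begin{proof}
We may assume $\sum a^2=1$. Then $W=|\sum a(\zeta)e_\zeta|^2$ is a probability density, $W\le M$, and $\hat W\ge\epsilon$ on $\Xi$. By Jensen's inequality and dissociativity,
\[
e^{\epsilon^2|\Xi|}\le\int W\prod_{\xi\in\Xi}e^{\epsilon\cos2\pi\xi y}\,dy\le M\int\prod_{\xi\in\Xi}(\cosh\epsilon+\sinh\epsilon\cos2\pi\xi y)\,dy\le Me^{\epsilon^2|\Xi|/2}.\qedhere
\]
\end{proof}

\begin{lemma}\label{grid}
Let $\phi:\T^l\to\Z$ be measurable. Suppose that its values on each axis-parallel line contain no dissociated set of more than $Y$ elements. Then for every integer $R\ge1$ there is an integer $R^l$-cube $V$ with $|\{\phi\notin V\}|\le lY/R$.
\end{lemma}

\begin{proof}
The case $l=0$ is trivial. For $l\ge1$ and $x\in\T$, induction gives an $R^{l-1}$-cube $V_x$ for $\phi(x,\cdot)$. There are countably many integer cubes, so the choice can be made measurable. Let $\phi'(x,y)=\phi(x,y)$ if this value lies in $V_x$, and $\phi'(x,y)=0$ otherwise. Then $|\{\phi'\ne\phi\}|\le(l-1)Y/R$.

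Choose $y,x_0,\dots,x_R$ independently at random. Call $i$ isolated if $\phi'(x_i,y)$ is not in the cube generated by the other $R$ values. The values at isolated indices are distinct and dissociated, so there are at most $Y$ of them. By symmetry, $0$ is isolated with probability at most $Y/R$. If it is not isolated, then $\phi'(x_0,y)\in V_{x_1}+\dots+V_{x_R}$. A suitable choice of $x_1,\dots,x_R$ finishes the proof.
\end{proof}

\subsection{Descent Through the Derivatives}
\begin{proof}[Proof of Theorem \ref{inverse}]
For $h\in\T^l$ and $l\le s$, H\"older's inequality gives $\|\Delta_hg\|_4\le1$. Let $\mu_h(\xi)=|\widehat{\Delta_hg}(\xi)|^2$, a measure on $\Z$ of mass at most $1$. By Parseval's identity in $k$,
\begin{equation}\label{conv}
\int_\T\mu_{(h,k)}(\zeta)\,dk=\sum_\xi\mu_h(\xi)\mu_h(\xi+\zeta).
\end{equation}
Put $S_0=S$ and $S_{l+1}=S_l-S_l$. It follows by induction that
\begin{equation}\label{few}
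\log|S_l|\le2^l/\delta,\qquad\int_{\T^l}\mu_h(\Z\setminus S_l)\,dh\le2^l\delta^{2\kappa}.
\end{equation}

Let $X_s=\delta^{-2^{s+1}}$ and $X_l=X_{l+1}^{C_2s}$, with $C_2$ large. Taking $C_1=40C_2$ ensures $\delta^\kappa\le X_0^{-10}$. Suppose that $\|g\|_{U^{s+1}}>\delta$. We claim that for $l=s,s-1,\dots,0$ there is an integer $X_l$-cube $V$ with
\begin{equation}\label{heavy}
\int_{\T^l}\mu_h(V)\,dh\ge X_l^{-1}.
\end{equation}
For $l=s$ take $V=\{0\}$. For $l=0$ the claim contradicts the dispersion of $g$.

Assume that $V$ works for $l+1$. Write $X=X_{l+1}$ and $\epsilon=1/X$, and note that $X\ge\max(16,2^s/\delta)$. By \eqref{conv}, the set of $h\in\T^l$ for which some $\xi$ satisfies
\begin{equation}\label{coset}
\mu_h(\xi+V)\ge\epsilon/2
\end{equation}
has measure at least $\epsilon/2$. Discard $h$ if deleting one of its coordinates gives an $h'$ with $\mu_{h'}(\Z\setminus S_{l-1})>\epsilon^6/16$. By \eqref{few}, the remaining set $H$ has measure at least $\epsilon/4$. Let $\phi(h)$ be a measurable choice of $\xi$ on $H$, and let $\phi=0$ elsewhere.

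We check the hypothesis of Lemma \ref{grid}. Take $E$ from Lemma \ref{folner} and put $w=|E|^{-1/2}\sum_{\zeta\in E}e_\zeta$. Then $|w|^2$ is a probability density whose Fourier coefficients are at least $\frac12$ on $V$. Consider an axis-parallel line meeting $H$, with fixed coordinates $h'$ and free coordinate $k$. Put $G=\Delta_{h'}g$ and $G_1=\Pi_{S_{l-1}}G$, so that $\|G-G_1\|_2\le\epsilon^3/4$.

Let $\xi$ be the value of $\phi$ at a point of $H$ on this line, and let $U=(e_{-\xi}\Delta_kG)*|w|^2$. By \eqref{coset} we have $\|U\|_2^2\ge\epsilon/8\ge\epsilon^2$, while $\|U\|_4\le1$. Hence $\|U\|_1\ge\epsilon^3$. Replacing $G$ by $G_1$ changes $U$ by at most $\epsilon^3/2$ in $L^1$. Set
\[
F_y(u)=G_1(y-u)w(u),\qquad a(\zeta)^2=\int_\T|\hat F_y(\zeta)|^2\,dy .
\]
Parseval's identity in $u$ and the Cauchy--Schwarz inequality in $y$ give
\[
\frac{\epsilon^3}2\le\int_\T\Big|\int_\T F_{y+k}(u)\overline{F_y(u)}\,e(\xi u)\,du\Big|\,dy\le\sum_\zeta a(\zeta)a(\zeta+\xi).
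\]
The sequence $a$ does not depend on $k$. It is supported in $E-S_{l-1}$ and has $\sum a^2\le1$. By Lemma \ref{chang}, the hypothesis of Lemma \ref{grid} holds with $Y=8\epsilon^{-6}\log(|E||S_{l-1}|)\le X^C$.

We obtain an integer $X^{Cl}$-cube $V'$ containing $\phi(h)$ outside a set of measure $\epsilon/8$. Then $\int\mu_h(V+V')\,dh\ge\epsilon^2/16$, which proves \eqref{heavy} for $l$ if $C_2$ is large.
\end{proof}

\section{Dispersed Functions at a Single Scale}
\begin{recall}{single}
Let $A,B$ be disjoint with $|A|\le b+2$ and $|B|=b$. If $\|g_j\|_r\le1$ on $A$, $\|g_j\|_\infty\le1$ off $A$, and $g_j$ is $\tau$-dispersed on $B$, then $|\Theta(g)|\lesssim\tau^{20}$.
\end{recall}

From now on $\Gamma$ is as in Theorem \ref{main}, $\alpha_j\in\Z^d$, $s=\lceil3n/d\rceil$, and $\kappa=(C_1s)^s$. By \eqref{range}, $s\le4\log n/(C_0\log\log n)$ and $d\ge C_0\sqrt n$. For large $C_0$ this gives $\kappa\le(\log n)^s\le\sqrt n$, and hence
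\begin{equation}\label{room}
b\ge400\kappa .
\end{equation}
This is the only use of \eqref{range}. In particular, $2b+2\le D/2$ and $b>d/6$.

If $|A|\le D$, non-degeneracy makes $(L_j)_{j\in A}$ a surjective homomorphism from $\T^D$ to $\T^A$. Therefore
\begin{equation}\label{L1}
|\Theta(g)|\le\prod_{j\in A}\|g_j\|_1\prod_{j\notin A}\|g_j\|_\infty .
\end{equation}

\subsection{A Tensor Form of the von Neumann Inequality}
\begin{lemma}\label{vN}
Let $A,B$ be disjoint with $|A\cup B|\le D/2$. If $g_j$ is bounded for $j\in B$, then
\[
|\Theta(g)|\le\prod_{j\in A}\|g_j\|_1\prod_{j\in B}\|g_j\|_{U^{s+1}}\prod_{j\notin A\cup B}\|g_j\|_\infty .
\]
\end{lemma}

\begin{proof}
Split the indices outside $A\cup B$ into sets $J_0,\dots,J_s$ of size at most $D/2$, and normalize those functions to be bounded by $1$. By non-degeneracy there are an integer $N\ne0$ and linear maps $M_i:\Z^B\to\Z^D$ such that
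\[
L_jM_iu=Nu_j\quad(j\in B),\qquad L_jM_i=0\quad(j\in A\cup J_i).
\]
Translate $v$ by $\sum_iM_iu_i$ and average over $u_0,\dots,u_s\in\T^B$. The factors indexed by $A$ do not change. Those indexed by $J_i$ do not depend on $u_i$. Those indexed by $B$ form $G(y+N\sum_iu_i)$, where $G=\bigotimes_{j\in B}g_j$ and $y=(L_jv)_{j\in B}$.

For fixed $v$, apply the Cauchy--Schwarz inequality once in each $u_i$. This bounds the average of the factors outside $A$ by $\|G\|_{U^{s+1}(\T^B)}=\prod_{j\in B}\|g_j\|_{U^{s+1}}$. Integrating in $v$ completes the proof.
\end{proof}

\subsection{Dual Functions}
We use the following case of Manners' theorem.

\begin{theorem}[{\cite[Theorem 1.1.5]{Ma}}]\label{manners}
Let $L_0,\dots,L_n$ be integer linear forms in $D$ variables. There is $\gamma>0$ with the following property. If $P$ is a prime modulo which the tensors $L_j\otimes L_j$ are linearly independent, and $g_j:\mathbb F_P\to\mathbb C$ are bounded by $1$, then $\big|\mathbb E_{v\in\mathbb F_P^D}\prod_jg_j(L_jv)\big|\le\min_j\|g_j\|_{U^2}^{\gamma}$.
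\end{theorem}

By non-resonance this applies to all large $P$. For trigonometric polynomials restricted to $P^{-1}\Z/\Z$ with $P$ large, both sides equal their counterparts on $\T$. Approximating by Fej\'er means, we get
\begin{equation}\label{U2}
|\Theta(g)|\le\min_j\|\hat g_j\|_\infty^{\gamma/2}\qquad\text{if all }\|g_j\|_\infty\le1 .
\end{equation}

Given the functions in the other slots, the \emph{dual function} $\mathcal D_i$ is defined by $\Theta(g)=\int g_i\mathcal D_i$.

\begin{lemma}\label{dual}
Let $1<r\le2$ and $|A|<D$. Suppose that $\|g_j\|_r\le1$ on $A$ and $\|g_j\|_\infty\le1$ off $A$. There is $\gamma'>0$, depending only on $r$ and the forms, such that for $i\in A$ and $\eta>0$,
\[
|\Theta(g)|\lesssim\|\hat g_i\|_\infty^{\gamma'},\qquad\sum_{|\hat{\mathcal D}_i(\xi)|\le\eta}|\hat{\mathcal D}_i(\xi)|^2\lesssim\eta^{\gamma'} .
\]
\end{lemma}

\begin{proof}
Let $\epsilon=|\Theta(g)|>0$ and $j\ne i$. By \eqref{L1}, $|\mathcal D_j|\le1$. Putting $\overline{\mathcal D_j}$ in slot $j$ therefore gives the value $\|\mathcal D_j\|_2^2\ge\|\mathcal D_j\|_{r'}^{r'}\ge\epsilon^{r'}$.

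Truncate the functions indexed by $A\setminus\{j\}$ at height $\lambda=(2D\epsilon^{-r'})^{1/(r-1)}$. Each changes by at most $\lambda^{1-r}$ in $L^1$, so by \eqref{L1} the modulus of the value stays above $\epsilon^{r'}/2$. Now \eqref{U2} gives $\|\hat{\mathcal D}_j\|_\infty\gtrsim\epsilon^{O(1)}$. In other words, $g_j$ can be replaced by a character in the original, untruncated form, which remains $\gtrsim\epsilon^{O(1)}$ in modulus.

Do this in turn for all $j\ne i$. What is left is one Fourier coefficient of $g_i$, and the first bound follows. For the second, put in slot $i$ the conjugate of the part of $\mathcal D_i$ made up of its coefficients of size at most $\eta$.
\end{proof}

\subsection{Replacing the Dispersed Functions}
\begin{proof}[Proof of Theorem \ref{single}]
Define $\delta$ and $\theta$ by $\theta=\delta^{2\kappa}$ and $\tau=\theta^{10}$. Let $q=\max(2^{s+2},r')$. By \eqref{L1} we may assume that $\tau$ is small. We may also assume $|\Theta(g)|\ge\tau^{20}$.

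We replace the $g_i$ with $i\in B$, one at a time and without decreasing $|\Theta|$, by functions $u$ with $\|u\|_{q'}\le2/\delta$ such that
\begin{equation}\label{either}
\text{either }\ \|u\|_1\le6\delta,\qquad\text{or }u\text{ is bounded and }\|u\|_{U^{s+1}}\le2\delta .
\end{equation}
Lemma \ref{vN} and \eqref{room} will then give $|\Theta(g)|\le(6\delta)^b\lesssim\tau^{20}$.

Fix $i\in B$ and form $\mathcal D_i$ from the current functions. It is bounded by \eqref{L1}, and $\|\mathcal D_i\|_q\ge\tau^{20}$. Let $F=\overline{\mathcal D_i}/(3\|\mathcal D_i\|_q)$. We need $|\langle u,F\rangle|\ge|\langle g_i,F\rangle|$.

Apply Lemma \ref{dual} with the set $A\cup B$, the exponent $q'$, and $\eta=e^{-1/\delta}$. The normalizations cost only a power of $\delta$. Hence, for small $\delta$, there is a set $S$ with
\begin{equation}\label{sparse}
|S|\le e^{2/\delta}\le e^{1/\delta^2},\qquad\|F-\Pi_SF\|_2\le\theta .
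\end{equation}

For an integer cube $V$, take $E$ from Lemma \ref{folner} and put $\beta=|E|^{-1}1_{E+V}*1_E$. Then $0\le\beta\le1$, $\beta=1$ on $V$, and $\beta$ is supported in $E+E+V$. By the Cauchy--Schwarz inequality, its inverse Fourier transform has $L^1$ norm at most $2$. Define $F_V$ by $\hat F_V=(1-\beta)\hat F$. Then $F_V$ is bounded, $\|F_V\|_q\le1$, and $F_V$ satisfies \eqref{sparse}.

Start with $V=\{0\}$. If $F_V$ is not $\theta$-dispersed, there is an integer $\theta^{-1}$-cube $V'$ with $\|\Pi_{V'\setminus V}F\|_2>\theta$, and we replace $V$ by $V+V'$. Each step raises $\|\Pi_VF\|_2^2$ by at least $\theta^2$. We thus reach a $\theta^{-3}$-cube $V$ for which $F_V$ is $\theta$-dispersed. Theorem \ref{inverse}, with $\delta^2$ in place of $\delta$, gives $\|F_V\|_{U^{s+1}}\le\delta^2$.

The spectrum of $F-F_V$ lies in a $C\theta^{-9}$-cube, and $C\theta^{-9}\le\tau^{-1}$. Since $g_i$ is $\tau$-dispersed,
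\[
|\langle g_i,F\rangle|\le\tau+\|F_V\|_2 .
\]
If $\|F_V\|_2\le\delta$, the right side is at most $2\delta$. As $\|F\|_q=\frac13$, there is $u$ with $\|u\|_{q'}=6\delta$ and $\langle u,F\rangle=2\delta$. Otherwise the right side is at most $2\delta^{-1}\|F_V\|_2^2\le2\delta^{-1}\langle F_V,F\rangle$, and we take $u=2\delta^{-1}F_V$. In both cases \eqref{either} holds.
\end{proof}

\begin{corollary}\label{local}
Under the hypotheses of Theorem \ref{single}, for all integers $\nu_j$ and all $\omega$ in a bounded subset of $C_c^\infty(\R^D)$,
\[
\Big|\int_{\R^D}\omega(v)\prod_{j=0}^n(e_{\nu_j}g_j)(L_jv)\,dv\Big|\lesssim\tau^{20}.
\]
\end{corollary}

\begin{proof}
Periodize $\omega$ and expand it in a Fourier series. A frequency outside $\sum_j\Z L_j$ contributes $0$, and any other can be absorbed into the $\nu_j$. A translate of an $X$-cube lies in an $(X+1)$-cube. So for $\tau\le\frac12$, modulating a $\tau$-dispersed function gives a $2\tau$-dispersed one, and Theorem \ref{single} applies. For $\tau>\frac12$ use \eqref{L1}.
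\end{proof}

\section{Invariant Symbols Adapted to Subspaces of Dimension $(1-o(1))n$}
\begin{recall}{main}
Let $\Gamma$ be rational, non-degenerate, and non-resonant, and assume \eqref{range}. For invariant $m\in\mathcal M_\Gamma$ we have $T_m:L^{p_1}\times\dots\times L^{p_n}\to L^p$ whenever $1<p_j\le\infty$ and $0<\frac1p=\sum\frac1{p_j}\le\frac d6$.
\end{recall}

\subsection{Reduction to a Local Estimate}
Fix $\rho>0$ so small that if $|L_jv-\frac12|\le2\rho$ for some $D$ of the indices, then $0<L_jv<1$ for all $j$. For $I=[z,z+\ell)$ let $f^I(y)=f(z+\ell y)$, regarded as a function on $[0,1)=\T$.

Suppose that to each dyadic $I$ is assigned a function $\omega_I$ in a fixed bounded subset of $C_c^\infty(\R^D)$. Assume that $\omega_I$ is supported where all $|L_jv-\frac12|\le\rho$, and that
\begin{equation}\label{marg}
\int\omega_I(v)h(L_jv)\,dv=0\qquad\text{for all }j\text{ and all bounded }h .
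\end{equation}
Define $\Lambda_I(f)=\int\omega_I(v)\prod_{j=0}^nf_j^I(L_jv)\,dv$.

\begin{prop}\label{tree}
Let $1<r\le2$ with $r'$ an even integer, and let $A_0\subset\{0,\dots,n\}$ have $b$ elements. Let $\mathcal I$ be a finite family of dyadic subintervals of a dyadic interval $I_0$. Suppose that all $|f_j|\le1$ and that $\|f_j^I\|_r\le\sigma_j$ for $j\in A_0$ and $I\in\mathcal I$. Then
\[
\sum_{I\in\mathcal I}|I||\Lambda_I(f)|\lesssim\sigma|I_0|,\qquad\text{where }\sigma=\prod_{j\in A_0}\sigma_j .
\]
\end{prop}

\begin{lemma}
Proposition \ref{tree} implies Theorem \ref{main}.
\end{lemma}

\begin{proof}
Let $1<q_j<\infty$ with $\sum_{j=0}^n1/q_j<b$. Choose $r$ close to $1$, and then $\theta_j\in(r/q_j,1]$ with $\sum\theta_j\le b$. The vector $(\theta_j)$ is a convex combination of indicators of sets of size at most $b$. Taking geometric means, Proposition \ref{tree} gives the bound $|I_0|\prod_j\sigma_j^{\theta_j}$ if $|f_j|\le1$ and $\|f_j^I\|_r\le\sigma_j\le1$ for all $j$ and all $I\in\mathcal I$.

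Suppose only that $\|f_j^I\|_{q_j}\le1$ for $I\in\mathcal I$. Split $f_j=\sum_{l\ge0}2^lf_{j,l}$ by level sets, with $|f_{j,l}|\le1$ and $\|f_{j,l}^I\|_r\lesssim2^{-lq_j/r}$. Since $q_j\theta_j>r$, summing gives $\sum_{\mathcal I}|I||\Lambda_I(f)|\lesssim|I_0|$.

Now run the usual stopping time. The children of $J$ are the maximal dyadic $J'\subset J$ on which the average of some $|f_j|^{q_j}$ exceeds $2(n+1)$ times its average on $J$. For any finite sum we obtain
\begin{equation}\label{sp}
\sum_I|I||\Lambda_I(f)|\lesssim\sup_{\mathcal J}\sum_{J\in\mathcal J}|J|\prod_{j=0}^n\|f_j^J\|_{q_j}.
\end{equation}
Here $\mathcal J$ ranges over the sparse families of intervals, meaning that the $J\in\mathcal J$ contain pairwise disjoint sets of measure at least $|J|/2$.

Next we bound $\int f_0T_m(f_1,\dots,f_n)$ by the right side of \eqref{sp}, for bounded $f_0$ of compact support. Let $\mathcal N_j=\sum_{i=1}^d(\partial_{t_i}-\alpha_{j,i}\partial_x)^2$, so that $\mathcal N_0$ is the Laplacian in $t$. By dominated convergence we may keep only finitely many Littlewood--Paley pieces of $K$. Thus
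\[
K(t)=\sum_k2^{-kd}(\mathcal N_0^{n+1}\psi_k)(2^{-k}t),
\]
with $\psi_k$ in a bounded set of Schwartz functions. Cutting the $\psi_k$ into dyadic annuli and rescaling writes $K$ as a rapidly convergent series of such finite sums, in which the $\psi_k$ are supported in a small fixed ball. It suffices to treat one of these.

Let $\chi_0$ be a bump of integral $1$ supported close to $\frac12$. For $|I|=2^k$ put
\[
\omega_I=\mathcal N_0\cdots\mathcal N_n\big[\chi_0(x)\psi_k(t)\big].
\]
The vector fields in $\mathcal N_j$ annihilate $L_j$, so \eqref{marg} holds. Also $\int\omega_I\,dx=\mathcal N_0^{n+1}\psi_k$. Hence
\[
\int f_0T_m(f_1,\dots,f_n)=\sum_k\int_\R\Lambda_{[z,z+2^k)}(f)\,dz .
\]
This is an average of the sums $\sum_I|I|\Lambda_I(f)$ over translates of the dyadic grid, so \eqref{sp} applies.

Finally, choose $1<q_j<p_j$ with $1/q_j$ close to $1/p_j$. Put $W=\prod_{j=1}^n(M|f_j|^{q_j})^{1/q_j}$, where $M$ is the Hardy--Littlewood maximal operator, so that $\|W\|_p\lesssim\prod\|f_j\|_{p_j}$. If $p>1$, take $1<q_0<p'$. Then \eqref{sp} is $\lesssim\int W(M|f_0|^{q_0})^{1/q_0}$, and duality finishes the proof.

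If $p\le1$, take $q_0$ large, which is possible since $1/p<b$. For $|f_0|\le W^{p-1}$ each term in \eqref{sp} is at most $|J|\inf_JW^p$. Hence $\int|T_m(f)|W^{p-1}\lesssim\int W^p$, and H\"older's inequality gives $\int|T_m(f)|^p\lesssim\int W^p$.
\end{proof}

The rest of the paper proves Proposition \ref{tree}. Trigonometric polynomials on $\R$ may now have arbitrary real frequencies.

\subsection{Regularization}
\begin{lemma}\label{corona}
Let $|f|\le1$ and $\tau=2^{-i}$ with $i\ge1$. There are a family $\mathcal S\ni I_0$ of dyadic subintervals of $I_0$ with $\sum_{I\in\mathcal S}|I|\lesssim\tau^{-2}|I_0|$ and, for each dyadic $I\subset I_0$, a trigonometric polynomial $P_I$ such that:
\begin{enumerate}
\item $|P_I|\le1$ on $\R$, and its frequencies lie in a $C\tau^{-4}$-cube;
\item $(f-P_I)^I$ is $\tau$-dispersed;
\item if $I\notin\mathcal S$, then $P_I$ is the polynomial of the parent of $I$.
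\end{enumerate}
\end{lemma}

\begin{proof}
We pass a function $Q$ and a counter $c$ from each interval to its children, starting from $(Q,c)=(0,0)$ at $I_0$. At $I$, repeat the following step as long as some integer $\tau^{-1}$-cube $V$ has $\|\Pi_V(f-Q)^I\|_2>\tau/2$. Let $u$ be the trigonometric polynomial with $u^I=\Pi_V(f-Q)^I$. Replace $Q$ by the pointwise projection of $Q+u$ onto the closed unit disc, and raise $c$ by $1$. If $c$ reaches $8\tau^{-2}$, reset $(Q,c)$ to $(0,0)$.

Consider $\|(f-Q)^I\|_2^2+\tau^2c/8$, which is initially at most $1$. Each step lowers it by at least $\tau^2/8$, because projecting onto the disc does not increase the distance to $f$ and a reset does not increase the quantity. Passing to the children preserves its average. So the process stops at each $I$, and the intervals where a step occurs have total length at most $8\tau^{-2}|I_0|$. Together with $I_0$ they form $\mathcal S$.

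At all times $Q(x)=F(\zeta_1x,\dots,\zeta_Nx)$, where $N\le8\tau^{-3}$ and $F$ is a function on $\T^N$ bounded by $1$. Each step uses fresh variables, so the Lipschitz constant of $F$ in each variable is at most $4\pi3^{1/\tau}$. Replace the final $F$ at $I$ by its Fej\'er mean of degree less than $2^k$ in each variable, where $k=\lceil C/\tau\rceil$. This changes $Q$ by at most $\tau/2$ and defines $P_I$. Its frequencies lie in the cube generated by the $Nk$ numbers $2^l\zeta_j$, $0\le l<k$.
\end{proof}

\subsection{Main Contribution}
\begin{prop}\label{para}
Let $r,A_0,\mathcal I,I_0$ be as in Proposition \ref{tree}. Let $A_0\subset A$ with $|A|\le D$, and let $0<\tau\le1$. Suppose that all $|g_j|\le1$ on $\R$ and that:
\begin{enumerate}
\item for $j\notin A$, $g_j$ is a trigonometric polynomial with frequencies in a $C\tau^{-4}$-cube;
\item for $b+2$ indices $j\notin A_0$, $g_j^I$ is $\tau$-dispersed for all $I\in\mathcal I$;
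\item $\|g_j^I\|_r\le\sigma_j$ for $j\in A_0$ and $I\in\mathcal I$.
\end{enumerate}
Then $\sum_{I\in\mathcal I}|I||\Lambda_I(g)|\lesssim\tau^8\sigma|I_0|$.
\end{prop}

\begin{proof}
Put $\sigma_j=1$ for $j\notin A_0$. Enlarge $A$ to a set $A'$ of $D$ indices, and use the coordinates $y_j=L_jv$, $j\in A'$. Dilates and sums of cubes are cubes. So $G=\prod_{j\notin A}g_j(L_jv)$ is a trigonometric polynomial in $y$ with frequencies in $Z^{A'}$, for some $O(\tau^{-4})$-cube $Z$. Its coefficients are at most $1$ in modulus.

Let $Z'$ be the $r'$-fold sumset of $Z$, which contains $Z-Z$. For a dyadic length $\ell$ and a small constant $c>0$, put
\[
\eta_\ell=\max_{0\ne\zeta\in Z'}\min\Big(\ell|\zeta|,\frac1{\ell|\zeta|}\Big),\qquad\eta=c\,\tau^{20}|Z|^{-D-r'} ,
\]
an empty maximum being $0$. Call $\ell$ \emph{exceptional} if $\eta_\ell\ge\eta$.

\subsubsection{Exceptional Lengths}
On the non-zero elements of an $X$-cube, $\lfloor\log_2|\zeta|\rfloor$ takes $O(X^2)$ values. Indeed, $2k$ values provide $k$ elements with distinct subset sums, so that $2^k\le(2k+1)^X$. Since $\log(1/\eta)\lesssim\tau^{-4}$, there are $O(\tau^{-12})$ exceptional lengths. By Corollary \ref{local}, each contributes $O(\tau^{20}\sigma|I_0|)$, which is acceptable.

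Sort the other lengths into classes according to the set $\{\zeta\in Z':\ell|\zeta|<1\}$. There are $O(\tau^{-8})$ classes, and $\sum_\ell\eta_\ell\le4\eta$ over each class. It suffices to bound one class by $O(\tau^{20}\sigma|I_0|)$. So assume that all lengths in $\mathcal I$ belong to one class.

\subsubsection{Separated Frequencies}
The relation $\ell|\zeta-\zeta'|<1$ on $Z$ forces $\ell|\zeta-\zeta'|\le\eta_\ell$. It is therefore an equivalence relation, and it is the same throughout the class. Choose a set of representatives $Z_0\ni0$, and let $\mathcal E$ be the span of the $e_\zeta$ with $\zeta\in Z_0$.

Fix $I=[z,z+\ell)\in\mathcal I$. Distinct elements of $Z_0$ differ by at least $1/(\ell\eta_\ell)$, so the $e_\zeta^I$ are almost orthonormal. In particular, the coefficients of $u\in\mathcal E$ have $\ell^1$ norm at most $2|Z|\|u^I\|_2$. If $\phi\in C^1[0,1]$ has mean zero, then $|\int\phi e_\zeta^I|\lesssim\eta_\ell\|\phi\|_{C^1}$ for all $\zeta\in Z'$. Hence, for such $\phi$ and any $u_1,\dots,u_{r'}\in\mathcal E\cup\overline{\mathcal E}$,
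\begin{equation}\label{equi}
\Big|\int_0^1\phi\,u_1^I\cdots u_{r'}^I\Big|\lesssim\eta_\ell|Z|^{r'}\|\phi\|_{C^1}\prod_i\|u_i^I\|_{r'} .
\end{equation}

In $G(z\mathbf 1+\ell y)$, where $\mathbf 1=(1,\dots,1)$, replace each frequency in $y$ by its representative. Let $Q_I$ be the sum of the resulting terms that depend only on $(y_j)_{j\in A}$. Integrating the other terms by parts shows that, for $\Omega$ in a bounded subset of $C_c^\infty((0,1)^{A'})$,
\begin{equation}\label{factor}
\int\Omega(y)G(z\mathbf 1+\ell y)\,dy_{A'\setminus A}=Q_I(y_A)\int\Omega(y)\,dy_{A'\setminus A}+O(\eta_\ell|Z|^D).
\end{equation}

Fix a smooth $\chi\ge0$ that equals $1$ for $|y-\frac12|\le\rho$ and is supported in $|y-\frac12|\le2\rho$. Define
\[
\mathcal B_I(h)=\int Q_I(y_A)\prod_{j\in A}\chi(y_j)h_j(y_j)\,dy_A,\qquad N_I(h)=\sup\Big\{\Big|\int_0^1hu^I\Big|:u\in\mathcal E,\ \|u^I\|_{r'}\le1\Big\}.
\]
Let $\phi_0=1$ and, for $\nu\ne0$, let $\phi_\nu=e_\nu-\int\chi e_\nu/\int\chi$. Thus $\chi\phi_\nu$ has mean zero when $\nu\ne0$.

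Expand $\Psi=\int\omega_I\,dy_{A'\setminus A}$ in a Fourier series on $\T^A$, rewrite it in terms of the $\phi_\nu$, and multiply by $\prod\chi(y_j)$. This gives
\[
\Psi(y_A)=\sum_{\nu\in\Z^A}a_I(\nu)\prod_{j\in A}(\chi\phi_{\nu_j})(y_j),
\]
with coefficients that decay rapidly, uniformly in $I$. Integrate in all variables, and then in all but $y_j$. By \eqref{marg}, we find that $a_I(0)=0$ and that the terms with $\nu$ supported exactly on $\{j\}$ sum to zero. We may thus keep only those $\nu$ with at least two non-zero entries. By \eqref{factor},
\begin{equation}\label{expand}
|\Lambda_I(g)|\lesssim\sum_\nu|a_I(\nu)|\,\big|\mathcal B_I\big((\phi_{\nu_j}g_j^I)_{j\in A}\big)\big|+\eta_\ell|Z|^D\sigma .
\end{equation}
The last term contributes $O(\tau^{20}\sigma|I_0|)$ in total.

Fix $\nu$, and let $A_1\subset A$ consist of two indices with $\nu_j\ne0$. Keep $h_j=\phi_{\nu_j}g_j^I$ for $j\in A\setminus A_1$, and let the other two functions be arbitrary. At least $b$ dispersed functions lie outside $A_0\cup A_1$. Using \eqref{factor} with $\Omega=\prod_{j\in A'}\chi(y_j)$ and then Corollary \ref{local}, we get
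\begin{equation}\label{B}
|\mathcal B_I(h)|\lesssim\tau^{20}\prod_{j\in A_0\setminus A_1}\sigma_j\prod_{j\in A_1}\|h_j\|_r .
\end{equation}

The left side depends on $h_j$ only through the integrals $\int\chi h_ju^I$ with $u\in\mathcal E$. By \eqref{equi} with $\phi=\chi^{r'}-\int\chi^{r'}$, we have $\|\chi u^I\|_{r'}\gtrsim\|u^I\|_{r'}$ on $\mathcal E$. The Hahn--Banach theorem therefore lets us replace $\|h_j\|_r$ in \eqref{B} by $N_I(\chi h_j)$. By \eqref{expand} and the Cauchy--Schwarz inequality, it remains to prove
\begin{equation}\label{bessel}
\sum_{I\in\mathcal I}|I|\,N_I(\phi g_j^I)^2\lesssim\|\phi\|_{C^1}^2\sigma_j^2|I_0|\qquad\text{whenever }\int_0^1\phi=0 .
\end{equation}

\subsubsection{A Bessel Inequality in $L^r$}
Write $g=g_j$ and normalize $\|\phi\|_{C^1}=1$. Treating the maximal intervals of $\mathcal I$ separately, we may assume $I_0\in\mathcal I$.

Let $\mathcal E_k$ be the space of functions on $I_0$ that agree with an element of $\mathcal E$ on each dyadic interval of length $2^{-k}|I_0|$. Let $G_k$ be the function of least $L^r$ norm with $\int G_ku=\int gu$ for all $u\in\mathcal E_k$. By duality, $G_k=|u|^{r'-2}\bar u$ for some $u\in\mathcal E_k$. Put $d_k=G_{k+1}-G_k$.

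The minimization splits over the intervals of length $2^{-k}|I_0|$, and the functions $g$, $G_{k+1}$, and $(G_k+G_{k+1})/2$ are all competitors. So for dyadic $I$ of at least that length,
\[
\|G_k^I\|_r\le\|G_{k+1}^I\|_r\le\|g^I\|_r .
\]
Recall from \cite{BCL} that $\|\frac{x+y}2\|_r^2+(r-1)\|\frac{x-y}2\|_r^2\le\frac12(\|x\|_r^2+\|y\|_r^2)$ for $1<r\le2$. If in addition $I\in\mathcal I$, this yields
\[
\|d_k^I\|_r^2\lesssim\|G_{k+1}^I\|_r^2-\|G_k^I\|_r^2\lesssim\sigma_j^{2-r}\big(\|G_{k+1}^I\|_r^r-\|G_k^I\|_r^r\big).
\]
Write $|I|=2^{-k(I)}|I_0|$. The differences on the right are non-negative for all dyadic $I$, and they telescope. Hence, for each $l\ge0$,
\begin{equation}\label{tele}
\sum_{I\in\mathcal I}|I|\,\|d_{k(I)+l}^I\|_r^2\lesssim\sigma_j^{2-r}\int_{I_0}|g|^r\le\sigma_j^2|I_0| .
\end{equation}

Let $\phi_{[l]}$ be the conditional expectation of $\phi$ on dyadic intervals of length $2^{-l}$, so that $|\phi-\phi_{[l]}|\le2^{-l}$. With $k=k(I)$, both $d_{k+l}$ and $g-G_{k+l}$ annihilate $\mathcal E_{k+l}$. Thus, for $u\in\mathcal E$,
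\[
\int\phi g^Iu^I=\int\phi G_k^Iu^I+\sum_{l\ge0}\int(\phi-\phi_{[l]})\,d_{k+l}^I\,u^I .
\]
Since $r'$ is even, $G_k$ is on $I$ a product of $r'-1$ elements of $\mathcal E\cup\overline{\mathcal E}$. So \eqref{equi} applies to the first integral, and
\[
N_I(\phi g^I)\lesssim\eta_{|I|}|Z|^{r'}\sigma_j+\sum_{l\ge0}2^{-l}\|d_{k(I)+l}^I\|_r .
\]
Together with \eqref{tele} and $\sum_\ell\eta_\ell\le4\eta$, this proves \eqref{bessel} and the proposition.
\end{proof}

\subsection{Summation}
\begin{proof}[Proof of Proposition \ref{tree}]
Let $\tau_i=2^{-i}$. For $j\notin A_0$ and $i\ge1$, Lemma \ref{corona} gives on each $I$ a decomposition $f_j=P_j^i+R_j^i$. We suppress $I$ from the notation. Put $P_j^0=0$ and $R_j^0=f_j$, which is $1$-dispersed.

Expand $\Lambda_I(f)$ according to the $i$-th decomposition, leaving the $f_j$ with $j\in A_0$ intact. Let $\Lambda_I^i$ be the sum of the terms with fewer than $b+2$ remainders. Then $\Lambda_I^0=0$, because at least $b+2$ indices lie outside $A_0$. By Corollary \ref{local}, $\Lambda_I^i\to\Lambda_I(f)$ as $i\to\infty$.

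To compare consecutive levels, write
\[
f_j=P_j^i+(P_j^{i+1}-P_j^i)+R_j^{i+1}.
\]
In a term of the resulting expansion, let $J_1$ and $J_2$ be the sets of indices carrying the second and the third summand. Then $\Lambda_I^i$ collects the terms with $|J_1|+|J_2|<b+2$, and $\Lambda_I^{i+1}$ collects those with $|J_2|<b+2$. Their difference consists of the $O(1)$ terms with
\[
|J_2|<b+2\le|J_1|+|J_2| .
\]

Note that $P_j^{i+1}-P_j^i=R_j^i-R_j^{i+1}$. After division by $2$, every factor indexed by $J_1\cup J_2$ is therefore bounded by $1$ and $\tau_i$-dispersed on $I$. Every factor outside $A=A_0\cup J_2$ is a trigonometric polynomial with frequencies in a $C\tau_i^{-4}$-cube, and $|A|\le2b+1\le D$.

Let $\mathcal S$ be the union of the families from Lemma \ref{corona} for the levels $i,i+1$ and all $j\notin A_0$. Group the $I\in\mathcal I$ according to the smallest $J\in\mathcal S$ containing them. Within a group the factors do not depend on $I$, so Proposition \ref{para} applies. We conclude that
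\[
\sum_{I\in\mathcal I}|I||\Lambda_I^{i+1}-\Lambda_I^i|\lesssim\tau_i^8\sigma\sum_{J\in\mathcal S}|J|\lesssim\tau_i^6\sigma|I_0| .
\]
Summing over $i\ge0$ proves Proposition \ref{tree}, and with it Theorem \ref{main}.
\end{proof}

\end{document}
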